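# On the Tate conjecture for Deligne–Lusztig varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Tate conjecture for the compactified Deligne–Lusztig varieties of any connected reductive group over a finite field, by determining their Chow motives.

## 1. Statement of the result

**1.1.** Let $k$ be an algebraic closure of $\mathbf F_q$, of characteristic $p$, and let $l\ne p$ be a prime. Let $G$ be a connected reductive group over $\mathbf F_q$ with Frobenius map $F$. Denote by $\mathcal B$ its flag variety and by $W$ its Weyl group, with simple reflections $I$ and length function $\ell$. For $w_1,\dots,w_r\in W$ put
$$X(w_1,\dots,w_r)=\{(B_0,\dots,B_r)\in\mathcal B^{r+1}:\ \mathrm{pos}(B_{i-1},B_i)=w_i,\ B_r=F(B_0)\}.$$
For a sequence $\mathbf J=(J_1,\dots,J_r)$ of subsets of $I$, define $\bar X(\mathbf J)$ in the same way with the conditions $\mathrm{pos}(B_{i-1},B_i)\in W_{J_i}$. This is a smooth projective variety over $k$. If $J_i=\{s_i\}$ and $w=s_1\cdots s_r$ is reduced, it is the compactification of $X(w)$ constructed in [DL, §9].

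Let $\mathbb L$ be the Lefschetz motive and $E$ a supersingular elliptic curve over $k$.

**Theorem 1.2.** *The Chow motive of $X=\bar X(\mathbf J)$, with rational coefficients, is a direct sum of motives of the form $\mathbb L^i$ and $h^1(E)\otimes\mathbb L^i$. In particular the cycle map*
$$CH^i(X)\otimes\mathbf Q_l\longrightarrow H^{2i}(X,\mathbf Q_l(i))$$
*is bijective for all $i$.*

Hence $X$ satisfies the Tate conjecture over every finite field of definition, and rational and numerical equivalence agree on $X$ up to torsion. The same holds for products of such varieties (see 2.3). There is no restriction on $p$ or $q$.

The prototype is Tate's treatment of the Fermat hypersurface of degree $q+1$ [Ta]. The cycle map for $GL_n$ was treated by Orlik [Or], and the Tate conjecture for certain varieties of orthogonal type by Li and Zhang [LZ]. For Picard groups see [Ha], [Ba]. Ohmori [Oh] proved the conjecture for Coxeter elements over the smallest field splitting $G$. Over that field the conjecture says nothing about classes on which Frobenius acts by a nontrivial root of unity, as it does for most cuspidal representations of exceptional groups. Algebraicity is also known for the quotients $(X\times X')/G^F$, see [L3] and [DMR, §3.4]; 2.5(a) below is a form of that result. To our knowledge the general case was open.

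**1.3.** Our proof has points in common with Lusztig's proof of cleanness in [L1]. There a cuspidal object is located in the direct image attached to some $w\in W$. The dependence on $w$ is controlled by cyclic shifts and a partition into line bundles taken from [DL, §1]. The object is then computed over one distinguished class, where the variety becomes a single orbit. We apply the same shifts and partition to the motive attached to a cuspidal representation. This motive is then computed from a Fourier coefficient, which sees only one orbit of a unipotent group (finitely many in types ${}^2A$ and $E_7$). On such an orbit $F$ can be eliminated from the equations.

These Fourier coefficients are Kawanaka's [Ka]. The ordinary Gelfand–Graev coefficient of Deligne–Lusztig cohomology was computed by Dudas [Du]. In good characteristic the coefficient we need is provided by [GM], [DM]. To reach all $p$ we imitate the definition of depth in [MP] and compare with characteristic zero, as in [CP]. The multiplicativity in 4.3 is an analogue of the tensor functors in [LO].

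We do not treat the Suzuki and Ree groups, nor the torus coverings of $X(w)$.

## 2. Preliminaries on motives

**2.1.** Motives have coefficients in $\bar{\mathbf Q}_l$ unless stated otherwise, and varieties are quasi-projective. Let $\mathsf M(X)$ be the motive with compact support of $X$, in the triangulated category of geometric motives over $k$ [Vo], [Kel]. We use localization, the Künneth formula, homotopy invariance, invariance under finite bijective morphisms, and $\mathsf M(X/\Gamma)=\mathsf M(X)^\Gamma$ for $\Gamma$ finite.

Chow motives form a full subcategory with the same Grothendieck group [Bo]. Since $K_n(k)$ is torsion for $n>0$ (Quillen), the finite sums of objects $\mathbb L^i[j]$ form a thick subcategory. We call them *Tate*. A Chow motive which is Tate is a sum of powers of $\mathbb L$.

Numerical motives form a semisimple category [Ja]. Let $\mathcal K$ be its Grothendieck ring modulo the relation $\mathbb L=1$. The simple numerical motives, up to twists by $\mathbb L$, form a $\mathbf Z$-basis of $\mathcal K$. Every geometric motive has a class in $\mathcal K$, and the Euler characteristic is a ring homomorphism $\dim:\mathcal K\to\mathbf Z$. The elements $\dim(N)[N]$ with $N$ invertible form a group $\Pi$, and they are linearly independent.

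**2.2.** If a finite group $\Gamma$ acts on $X$ and $\tau$ is a representation of $\Gamma$, let $[X]_\tau\in\mathcal K$ be the class of $(\tau\otimes\mathsf M(X))^\Gamma$. Fix a nontrivial character $\psi$ of $\mathbf F_p$. For a $\Gamma$-invariant function $h$ on $X$ put
$$[X,h]_\tau=[\{(x,t):t^p-t=h(x)\}]_{\tau\boxtimes\psi}.$$
We omit $\tau$ when $\Gamma=1$. These classes are additive in $X$, and $[X\times X',h+h']=[X,h][X',h']$. They are unchanged by pullback along an equivariant bijective morphism or affine line bundle. They are also unchanged by adding $g^p-g$ to $h$, for $g$ invariant. Moreover:

(a) *If a torus $S$ acts on $X$ preserving $h$, then $[X,h]=[X^S,h]$.*

(b) *If $\mathbf G_a$ acts on $X$ with $h(t\cdot x)=h(x)+t$, then $[X,h]=0$.*

For (a) we may take $S=\mathbf G_m$. Then $X-X^S$ is partitioned into pieces $Y\times\mathbf G_m$ on which $h$ comes from $Y$, and $[\mathbf G_m]=0$. In (b) we have $X=\mathbf A^1\times h^{-1}(0)$, and $[\mathbf A^1,t]=0$.

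**2.3.** Since $\mathrm{End}\,h^1(E)$ is a $2\times2$ matrix algebra, $h^1(E)=\xi\oplus\xi$ for a Chow motive $\xi$. From $\mathrm{Sym}^2h^1(E)=\mathbb L$ we get $\xi\otimes\xi=\mathbb L$. So $\mathcal K_0=\mathbf Z+\mathbf Z\xi$ is a subring of $\mathcal K$.

The curve $u^p-u=t^{q+1}$ is dominated by the Fermat curve of degree $q+1$, whose Jacobian is isogenous to a power of $E$ [SK]. The $\psi$-part of its $H^1$ has dimension $q$. Thus

(a) $[\mathbf A^1,t^{q+1}]=q\xi$.

**2.4.** Let $Y$ be a variety with two morphisms $\beta,\beta':Y\to\mathcal B$. Let $Y(w_1,\dots,w_r)$ be the variety of $(y,B_0,\dots,B_r)$ with $B_0=\beta(y)$, $B_r=\beta'(y)$ and $\mathrm{pos}(B_{i-1},B_i)=w_i$. Let a finite subgroup $\Gamma\subset G$ act on $Y$ compatibly with $\beta,\beta'$, and let $h$ be an invariant function on $Y$. We claim:

(a) *$[Y(w_1,\dots,w_r),h]_\tau$ depends only on the product $w_1\cdots w_r$. If $Y$ is a point, the motive of $Y(w_1,\dots,w_r)$ is Tate.*

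Adjacent entries whose lengths add can be merged, so it suffices to consider words in $I$ up to braid moves. Suppose a word contains $s,s$, with corresponding Borel subgroups $B,B',B''$. We use the partition of [L1, 2.2]. The part $B=B''$ is an affine line bundle over the variety of the word with both letters removed. The part $B\ne B''$ is the complement of a section in an affine line bundle over the variety of the word with one letter removed, so its class is $0$. Both assertions follow, the second by induction on the length of the word.

For a representation $\rho$ of $G^F$, extend $w\mapsto[X(w)]_\rho$ to a linear map $R_\rho:\mathbf Q[W]\to\mathcal K\otimes\mathbf Q$. Put $t_J=\sum_{w\in W_J}w$. Then

(b) $[\bar X(\mathbf J)]_\rho=R_\rho(t_{J_1}\cdots t_{J_r})$ *and* $R_\rho(ab)=R_\rho(bF(a))$.

The first formula follows from (a). For the second, use also the bijective morphism $X(w,w')\to X(w',F(w))$ given by $(B_0,B_1,B_2)\mapsto(B_1,B_2,F(B_1))$.

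**2.5.** We claim:

(a) *$\mathsf M(X(w)\times X(w'))^{G^F}$ is Tate.*

Lang's theorem identifies $(G\times X(w)\times X(w'))/G^F$ with
$$\Sigma=\{(g,B,B'):\mathrm{pos}(B,{}^gF(B))=w,\ \mathrm{pos}(B',{}^gF(B'))=w'\}.$$
Now $\mathsf M(G)^{G^F}\cong\mathsf M(G)$ has the summand $\mathbb L^{\dim G}$. So it is enough to show that $\mathsf M(\Sigma)$ is Tate.

The map $\Sigma\to\mathcal B\times\mathcal B$ is $G$-equivariant, where $G$ acts on $g$ by $F$-conjugation. Each orbit in $\mathcal B\times\mathcal B$ is paved by affine spaces which lift to $G$, so it suffices to treat one fibre. If $\mathrm{pos}(B,B')=v$, the map $g\mapsto({}^gF(B),{}^gF(B'))$ makes this fibre a torsor under $F(B)\cap F(B')$ over a variety $Y(w,F(v),w'^{-1})$ with $Y$ a point. Such a torsor is a tower of $\mathbf G_m$-torsors and affine line bundles. Hence 2.4(a) gives (a).

By the partition in 2.4, (a) holds also for a product of two varieties $\bar X(\mathbf J)$. Let $\rho$ be irreducible and put $N(\mathbf J)=(\rho\otimes\mathsf M(\bar X(\mathbf J)))^{G^F}$. By Poincaré duality, $N(\mathbf J')\otimes N(\mathbf J)^\vee$ is a sum of powers of $\mathbb L$. Therefore $\mathrm{End}\,N(\mathbf J)$ is the full algebra of graded endomorphisms of the cohomology of $N(\mathbf J)$.

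If $N(\mathbf J)\neq0$, an idempotent of rank one cuts out a summand $N_\rho$. Then $N_\rho\otimes N_\rho^\vee$ is the unit motive, and each $N(\mathbf J')\otimes N_\rho^\vee$ is a sum of powers of $\mathbb L$. Write $R_w$ for the virtual character $\sum(-1)^iH^i_c(X(w))$. Using 2.4(b) we obtain:

(b) *$N(\mathbf J)=0$ unless $\rho$ is unipotent. For unipotent $\rho$ there is an invertible Chow motive $N_\rho$ such that every $N(\mathbf J)$ is a sum of twists of $N_\rho$. With $\mu_\rho=\dim(N_\rho)[N_\rho]\in\Pi$ we have $R_\rho(w)=\langle\rho,R_w\rangle\mu_\rho$.*

**2.6.** Theorem 1.2 will follow from:

(a) *$\mu_\rho\in\mathcal K_0$ for every unipotent $\rho$.*

Indeed (a) says that $N_\rho$ is numerically isomorphic to a tensor power of $\xi$. Lifts of inverse isomorphisms compose to a nonzero scalar, so the two Chow motives are isomorphic. This gives the decomposition over $\bar{\mathbf Q}_l$.

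Over $\mathbf Q$, let $A$ run through the motives $\mathbb L^i$ and $h^1(E)\otimes\mathbb L^i$. Their endomorphism rings are division algebras, and there are no maps between different ones because $E(k)$ is torsion. The evaluation map $\bigoplus_A\mathrm{Hom}(A,\mathsf M(X))\otimes_{\mathrm{End}A}A\to\mathsf M(X)$ becomes an isomorphism over $\bar{\mathbf Q}_l$, hence is one. Finally $h^1(E)$ has no rational Chow groups and no even cohomology, which gives the assertion on the cycle map.

We prove (a) for all $q$ by induction on the semisimple rank. It is equivalent to $[\bar X(\mathbf J)]\in\mathcal K_0$ for all $\mathbf J$. So we may assume that $G$ is adjoint and that $F$ permutes its simple factors $G_1,\dots,G_m$ transitively. Every element of $W$ is then $F$-conjugate to some $w$ in the Weyl group of $G_1$, and $X(w)$ maps bijectively onto the corresponding variety for $(G_1,F^m)$. By 2.4(b) we may take $G$ simple.

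A noncuspidal unipotent $\rho$ occurs in some $\bar X(\mathbf J)$ with all $J_i$ inside one proper $F$-stable subset of $I$. That variety is a disjoint union of varieties for a proper Levi subgroup. So it remains to prove (a) for $G$ simple adjoint and $\rho$ cuspidal.

## 3. Preliminaries on Fourier coefficients

**3.1.** In 3.1 and 3.2 the group $G$ is arbitrary. For a real cocharacter $x$, let $U_{x>r}$ be generated by the root subgroups with $\alpha(x)>r$, and define $U_{x\ge r}$ similarly. For rational $x$, write $\mathfrak g=\bigoplus\mathfrak g_i$ for the grading of $\mathrm{Lie}\,G$, and put
$$L=Z_G(x),\qquad U=U_{x>0},\qquad V=U_{x\ge2}.$$
Then $V/U_{x>2}=\mathfrak g_2$ as an $L$-module. We view $f\in\mathfrak g_2^*$ both as a homomorphism $V\to\mathbf G_a$ and as a linear form on $\mathfrak g$ vanishing on the other $\mathfrak g_i$. If $x$ is defined over $\mathbf F_q$, the characters of $\mathfrak g_2^F$ are the $\psi_f=\psi\circ\mathrm{Tr}_{\mathbf F_q/\mathbf F_p}\circ f$ with $f$ fixed by $F$.

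Until the end of 3.2, assume that $x$ is integral and that $x,f$ are defined over $\mathbf F_q$. Let $T'$ be an $F$-stable maximal torus of $L$, and $\sigma$ a cocharacter of $T'$ fixing $f$. Put $x'=x+\epsilon\sigma$ with $\epsilon>0$ small and rational, and $H=U_{x'>1}$. Thus $V\subset H\subset U$, and $H=V$ if $\sigma=0$.

Extend $f$ to $H$ by $f(\prod u_\alpha(t_\alpha))=\sum f(e_\alpha)t_\alpha$, where $e_\alpha=du_\alpha(1)$. This function has weight $2$ for $x'$, while each coordinate on $H$ has weight $>1$. So $f(hh')$ is linear in the coordinates of $h$ and $h'$, and $f$ is a homomorphism. The group $H'=F(H)$ is attached in the same way to $F\circ\sigma$, and $f(F(h))=f(h)^q$.

Let $\mathcal P$ be the variety of parabolic subgroups of some type $J\subset I$. Write $Q_z$ and $\mathfrak q_z$ for the subgroup and the Lie algebra given by $z\in\mathcal P$. Call $z$ *$H$-relevant* if $f$ vanishes on $\mathrm{Lie}\,H\cap\mathfrak q_z$. We claim:

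(a) *The points which are not $H$-relevant can be partitioned into finitely many locally closed pieces, each carrying an algebraic family of homomorphisms $\eta_z:\mathbf G_a\to H\cap Q_z$ with $f(\eta_z(t))=t$.*

Take a Borel subgroup containing $T'$ for which $x'$ is dominant. It normalizes $H$. On one of its orbits write $z=b(z)z_1$, with $z_1$ fixed by $T'$ and $b$ a morphism to the unipotent radical. For a root $\alpha$ of $H\cap Q_{z_1}$, the same weight argument gives
$$f(b(z)u_\alpha(t)b(z)^{-1})=c_\alpha(z)t,\qquad c_\alpha(z)=f(\mathrm{Ad}\,b(z)\,e_\alpha).$$
The point $z$ fails to be relevant exactly when some $c_\alpha(z)\ne0$. This proves (a).

Put $Z=\{z\in\mathcal P: z\text{ is fixed by }x,\ f(\mathfrak q_z)=0\}$. Every point of $\mathcal P$ is a $U$-translate of a unique point fixed by $x$, and $f$ is $U$-invariant on $\mathrm{Lie}\,V$. Hence

(b) *the set of $V$-relevant points is $\bigsqcup_{z\in Z}Uz$.*

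**3.2.** Let $n_\rho(f)$ be the multiplicity of $\psi_f$ in $\rho|_{V^F}$, and put $R_f=\sum_\rho n_\rho(f)R_\rho$. Thus $R_f(w)=[X(w)]_{\psi_f}$.

Let $y$ be a $G$-orbit on $\mathcal P\times F(\mathcal P)$, regarded also as a double coset in $W_J\backslash W/W_{F(J)}$. Put $t_y=\sum_{w\in y}w$ and $X_y=\bigcup_{w\in y}X(w)$, and define
$$\mathcal I_H(y)=[\{(h',z)\in H'\times\mathcal P:(z,h'F(z))\in y\},\ f(h')].$$

Let $U'$ be $U$ or $V$, with $H'\subset U'$. Put $\mathcal Y=\{u\in U':u^{-1}F(u)\in H'\}$ and $\varphi(u)=f(u^{-1}F(u))$. The map $(u,B)\mapsto(u^{-1}F(u),u^{-1}Bu)$ identifies $(\mathcal Y\times X_y)/U'^F$ with the variety of $(h',B)$ such that $\mathrm{pos}(B,{}^{h'}F(B))\in y$. The map $\mathcal B\to\mathcal P$ is Zariski locally trivial with fibre of class $|W_J|$. Therefore

(a) $\displaystyle |W_J|\,\mathcal I_H(y)=\sum_{\tau\in\mathrm{Irr}\,U'^F}[\mathcal Y,\varphi]_{\tau^*}[X_y]_\tau$.

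If $H=U'=V$, then $\mathcal Y=V$ and $\varphi=f^q-f$. The covering $t^p-t=\varphi$ consists of $p$ copies of $V$, which $v\in V^F$ permutes by translation by $-\mathrm{Tr}f(v)$. So (a) becomes

(b) $R_f(t_y)=|W_J|\,\mathcal I_V(y)$.

If $z$ is not $H$-relevant, then $F(z)$ is not $H'$-relevant. Apply 2.2(b) to the action $h'\mapsto h'\eta_{F(z)}(t)$. It shows that

(c) *only the $H$-relevant points $z$ contribute to $\mathcal I_H(y)$.*

Suppose now that $Z$ is finite and fixed by $\sigma$, and that the $H$-relevant points are those of $HZ$. For $z\in Z$, the group $H\cap Q_z$ is a product of root subgroups, and $H\to Hz$ is a trivial fibration in affine spaces. Pull back along it and take $h'F(h)$ as a new variable. Replacing $f(h)^q$ by $f(h)$, we get

(d) $\displaystyle\mathcal I_H(y)=\sum_{z\in Z}[\{(h,h')\in H\times H':(hz,h'F(z))\in y\},\ f(h')-f(h)]$.

Here $F$ is no longer applied to any variable. In the single-orbit case, the substitution $v=h^{-1}h'$ gives:

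(e) *Assume that $\mathfrak g_1=0$ and $Z=\{z_0\}$, where $\mathfrak q_{z_0}=\mathfrak g_{\le0}$. Then $R_f(t_y)=|W_J|\,[V\cap D_y,f]$, where $D_y=\{g\in G:(z_0,gz_0)\in y\}$.*

**3.3.** From now until the end of 4.4, $G$ is simple adjoint and $\rho$ is cuspidal unipotent. A tilde denotes the analogue of an object over an algebraic closure of the fraction field of the Witt vectors of $k$. The family of $\rho$ corresponds to the following special nilpotent orbit $\mathcal O\subset\tilde{\mathfrak g}$ (see [L2], [Ca, Ch. 13]).

| type | $\mathcal O$ |
|---|---|
| ${}^2A_{n-1}$, $n=m(m+1)/2$ | $(m,m-1,\dots,1)$ |
| $B_n$, $n=m(m+1)$ | $(2m+1,2m-1,2m-1,\dots,1,1)$ |
| $C_n$, $n=m(m+1)$ | $(2m,2m,\dots,2,2)$ |
| $D_n$, ${}^2D_n$, ${}^3D_4$, $n=m^2$ | $(2m-1,2m-1,\dots,1,1)$ |
| $E_6$, ${}^2E_6$ | $D_4(a_1)$ |
| $E_7$ | $A_4+A_1$ |
| $G_2$, $F_4$, $E_8$ | $G_2(a_1)$, $F_4(a_3)$, $E_8(a_7)$ |

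The orbit $\mathcal O$ is distinguished only in the last row. It is even except in types ${}^2A$ and $E_7$. It is always the Richardson orbit of a parabolic subgroup, whose type we now take as $J$. For even $\mathcal O$ we use the Jacobson–Morozov parabolic, and in $E_7$ we use one with Levi factor $A_4+A_1$ [Sp].

Call an orbit *toral* if the identity component of its reductive centralizer is a torus. We need two facts.

(a) *The closure of $\mathcal O$ contains no toral orbit other than $\mathcal O$.*

In exceptional types this is read off from [Ca, 13.1]. In type $A$, toral means that the parts are distinct. In type $C$ (resp. $B,D$) it means that all parts are even (resp. odd) and occur at most twice. A toral partition dominated by the listed one has at least as many parts, and its $j$-th smallest part is at least that of the listed one. So the two coincide.

(b) *$\rho$ occurs in the cohomology of some $\bar X(\mathbf J)$ with $J_1=J$.*

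The special character of the family is $j_{W_J}^W(\mathrm{sgn})$. Its product $\chi$ with $\mathrm{sgn}$ therefore has nonzero $W_J$-invariants. The family is stable under $\mathrm{sgn}$, and $\chi$ is the special character except in $E_7$, where it is the other character of degree $512$. In all cases $\rho$ has nonzero multiplicity in the almost character $R_\chi$ [L2, 4.23, 4.26]. So $\dim\circ R_\rho$ does not vanish on $t_J\mathbf Q[W]$. This space is spanned by the products $t_Jt_{J_2}\cdots t_{J_r}$, which proves (b).

**3.4.** Let $T$ be a maximally split $F$-stable maximal torus. Give cocharacters the inner product coming from the Killing form. We claim:

(a) *There are a rational cocharacter $x$ of $T$ and $f\in\mathfrak g_2^*$, both defined over $\mathbf F_q$, such that $n_\rho(f)>0$ and the following holds. For no nonzero $\mathbf F_q$-cocharacter $\nu$ of $L$ with $(x,\nu)\ge0$ does $f$ vanish on the $\nu$-positive part of $\mathfrak g_2$.*

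Let $\mathcal X$ be the set of real cocharacters $x$ of the split part of $T$ such that $\rho$ has a nonzero vector fixed by $U_{x>2}^F$. It contains a neighbourhood of $0$ and is stable under $W^F$. It is closed, since $U_{x_1>2}\supset U_{x>2}$ for $x_1$ near $x$. If $x\in\mathcal X$ is dominant, cuspidality forces $\alpha(x)\le2$ for all simple roots $\alpha$. So $\mathcal X$ is compact.

Choose $x\in\mathcal X$ dominant and of maximal norm. The polyhedron
$$\{x_1:\alpha(x_1)\le2\text{ whenever }\alpha(x)\le2\}$$
lies in $\mathcal X$. So $x$ is one of its vertices and is rational. Choose $f$ with $n_\rho(f)>0$. If a forbidden $\nu$ existed, we could conjugate $(\nu,f)$ under $L^F$ so that $\nu$ lies in $T$. Then $\psi_f$ is trivial on $U_{x+\epsilon\nu>2}^F$ for small $\epsilon>0$, while $|x+\epsilon\nu|>|x|$. This contradiction proves (a).

Fix such $x$ and $f$. Taking for $\nu$ a multiple of $x$ shows that $f\ne0$. Let $L'\subset L$ be the connected normal subgroup of codimension one whose cocharacters are orthogonal to $x$.

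(b) *The orbit $L'f$ is closed. The identity component $S$ of the reduced stabilizer of $f$ in $L'$ is a torus with no nonzero $\mathbf F_q$-cocharacter.*

If the orbit were not closed, Kempf's theorem over a perfect field [Kem, 4.3] would give a nonzero $\mathbf F_q$-cocharacter $\nu$ of $L'$ such that $\lim_{t\to0}\nu(t)f$ exists. This contradicts (a). So the orbit is affine, and $S$ is reductive [Ri]. By (a), $S$ has no nonzero $\mathbf F_q$-cocharacter. Being quasi-split, it is a torus.

For $\mathbf J$ as in 3.3(b), the element $R_f(t_{J_1}\cdots t_{J_r})=\sum_{\rho'}n_{\rho'}(f)[\bar X(\mathbf J)]_{\rho'}$ has nonnegative coefficients in the basis of $\mathcal K$, and it involves $[N_\rho]$. By 2.4(b) we have $|W_J|R_f(t_Ja)=R_f(t_Jat_{F(J)})$, so this element is a rational combination of the $R_f(t_y)$. Hence:

(c) *The $R_f(t_y)$ are not all zero. If they all lie in $\mathcal K_0\otimes\mathbf Q$, then $\mu_\rho\in\mathcal K_0$.*

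**3.5.** Given a maximal torus of $L$, lift $f$ to a form $\tilde f$ over the Witt vectors with the same set of nonzero root coordinates. Regard $\tilde f$ as an element of $\tilde{\mathfrak g}_{-2}$. We claim:

(a) *$-x$ is the semisimple element of an $\mathfrak{sl}_2$-triple through $\tilde f$; in particular $x$ is integral. The nilpotent orbit $\mathcal O'$ so defined is toral, and $Lf$ is open in $\mathfrak g_2^*$.*

The null cone of $L'$ in $\mathfrak g_2^*$ is a finite union of images of maps $L\times_PN\to\mathfrak g_2^*$, with $P$ parabolic and $N$ the positive part for a cocharacter of $L'$. These maps are proper over the Witt vectors. Since $f$ is not in the null cone, neither is $\tilde f$.

Choose a graded $\mathfrak{sl}_2$-triple through $\tilde f$, with semisimple element $-h\in\tilde{\mathfrak g}_0$. Then $x-h$ centralizes the triple and is orthogonal to $h$. If $x\neq h$, then $c(x-h)-h$ is orthogonal to $x$ for a suitable rational $c$, and it contracts $\tilde f$ to $0$. This is impossible, so $x=h$.

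Now use a maximal torus containing $S$. Then $\tilde S$ fixes $\tilde f$, and by semicontinuity it is the identity component of the stabilizer in $\tilde L'$. In both characteristics the $L$-orbit has dimension one more than the $L'$-orbit, since only the former has $0$ in its closure. So $\mathcal O'$ is toral, and $\dim Lf=\dim\tilde L\tilde f=\dim\mathfrak g_2$. This proves (a).

**3.6.** We claim:

(a) *$\mathcal O'=\mathcal O$. The set $Z$ is finite and nonempty, and $\dim(\mathfrak q_z\cap\mathfrak g_1)=\frac12\dim\mathfrak g_1$ for $z\in Z$. If $\mathcal O$ is even, the hypothesis of 3.2(e) holds.*

If $Z$ were empty, all $R_f(t_y)$ would vanish by 3.1(b) and 3.2(b),(c), contrary to 3.4(c). Let $z\in Z$, and lift $f$ and $z$ using a maximal torus of $L\cap Q_z$. Then $\tilde f$ lies in the nilradical of $\tilde{\mathfrak q}_z$. So $\mathcal O'\subset\bar{\mathcal O}$, and $\mathcal O'=\mathcal O$ by 3.3(a).

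A Richardson element lies in only finitely many nilradicals of type $J$, and its centralizer permutes them transitively. If $\mathcal O$ is even, this centralizer lies in the Jacobson–Morozov parabolic, so $\mathfrak q_z=\mathfrak g_{\le0}$.

In general, consider the vector bundle
$$\{(z',f')\in Lz\times\mathfrak g_2^*:f'(\mathfrak q_{z'})=0\}.$$
Its dimension is independent of the characteristic. It is at most $\dim\mathfrak g_2$, because the fibre over $\tilde f$ is finite and nonempty. As $Lf$ is open, the fibre over $f$ is finite. There are finitely many $L$-orbits of points fixed by $x$, so $Z$ is finite.

Finally $\dim\mathcal O=2\dim\mathcal P$, so the graded space $\tilde{\mathfrak q}_z$ is maximal isotropic for $\tilde f([\ ,\ ])$. Its part of degree $1$ is therefore Lagrangian in $\tilde{\mathfrak g}_1$. This proves (a).

## 4. End of the proof

**4.1.** Put $M=Z_G(S)$. This is an $F$-stable Levi subgroup, and $\tilde f$ is distinguished in the Lie algebra of $\tilde M$. Put $V_M=V\cap M$, and let $P_M$ be the parabolic subgroup of $M$ with Lie algebra $\mathrm{Lie}\,M\cap\mathfrak g_{\le0}$. The torus $S$ fixes the finite set $Z$ pointwise. We claim:

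(a) *$Q_z\cap M=P_M$ for all $z\in Z$, and the hypothesis of 3.2(e) holds for $M,x,f$ and the variety $M/P_M$.*

For even $\mathcal O$ the first assertion is part of 3.6(a). In the other two cases $\tilde f$ is regular in $\tilde M$. Then $L\cap M$ is a maximal torus, contained in $Q_z$, and $f$ is nonzero on each simple root space of $M$. The parabolic subgroup $Q_z\cap M$ contains none of these root subgroups, so it is the Borel subgroup $P_M$.

Now embed $M/P_M$ in $\mathcal P$ as $Mz$. Since $f$ vanishes on the nonzero weight spaces of $S$, the analogue of $Z$ for $M$ is $Mz\cap Z$. By the first assertion this is $\{z\}$. Also the grading of $\mathrm{Lie}\,M$ is even, because $\tilde f$ is distinguished. This proves (a).

If $S\ne1$, the induction hypothesis and 3.2(e) for $M$ give

(b) *$[V_M\cap D,f]\in\mathcal K_0\otimes\mathbf Q$ for any union $D$ of double cosets of $P_M$ in $M$.*

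Suppose that $\mathcal O$ is even and $S\neq1$. By 3.2(e) and 2.2(a),
$$R_f(t_y)=|W_J|\,[V\cap D_y,f]=|W_J|\,[V_M\cap D_y,f].$$
Thus (b) and 3.4(c) give $\mu_\rho\in\mathcal K_0$. This settles all forms of the types $B$, $C$, $D$ and $E_6$.

**4.2.** In this subsection $G$ has type ${}^2A$ or $E_7$. We claim:

(a) *$F(s)=s^{-q}$ for $s\in S$, and the form $\omega(a,b)=f([a,b])$ on $\mathfrak g_1$ is nondegenerate.*

In type ${}^2A$ the first assertion holds because the blocks of $M$ have distinct sizes. In $E_7$ the relative Weyl group of $M$ is $\{\pm1\}$ [Ho], and $S$ is not split.

Since $G$ is simply laced, the second assertion means that $\mathrm{ad}\,e:\mathfrak g_1\to\mathfrak g_{-1}$ is bijective. Here $e=\sum c_\alpha e_{-\alpha}$, the sum is over the simple roots of $M$, and all $c_\alpha\neq0$. We check this on each weight space of $S$.

In type $A$ the map is multiplication by $a+b$ between the two middle degrees of $k[a,b]/(a^i,b^j)$, with $i+j$ odd. Its matrix in the monomial bases is unitriangular.

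In $E_7$ the nonzero weight spaces are minuscule modules for $SL_5\times SL_2$ [ABS]. Those meeting $\mathfrak g_1$ have the form $N\otimes k^2$ with $N=\bigwedge^ik^5$. The condition becomes the bijectivity of $e^2:N_2\to N_{-2}$. This is clear for $i=0,1$, and by duality only $i=2$ remains. Let $ev_i=v_{i+1}$ and write $v_{ij}=v_i\wedge v_j$. The maps $N_2\to N_0\to N_{-2}$ are
$$v_{14}\mapsto v_{15}+v_{24},\quad v_{23}\mapsto v_{24};\qquad v_{15}\mapsto v_{25},\quad v_{24}\mapsto v_{25}+v_{34}.$$
They are bijective for every $p$. This proves (a).

In 3.1 take $T'=L\cap M$, and take for $\sigma$ a generic cocharacter of $S$. By (a), $\mathfrak a=H/V$ and $\mathfrak a'=H'/V$ are complementary Lagrangians in $U/V=\mathfrak g_1$, exchanged by $F$. Let $d$ be their dimension.

For $z\in Z$, the space $\mathfrak l_z=\mathfrak q_z\cap\mathfrak g_1$ is Lagrangian by 3.6(a). For $u\in U$, the point $uz$ is $H$-relevant exactly when the image of $u$ lies in $(\mathfrak a\cap\mathfrak l_z)^\perp=\mathfrak a+\mathfrak l_z$. This means that $uz\in Hz$. So 3.2(d) applies. The torus $S$ acts by conjugation on the varieties appearing there, since it fixes $z$ and $F(z)$. By 2.2(a) and 4.1(a),(b),

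(b) $\displaystyle\mathcal I_H(y)=\sum_{z\in Z}[\{v\in V_M:(z,vF(z))\in y\},f]\in\mathcal K_0\otimes\mathbf Q$.

Next we evaluate 3.2(a) with $U'=U$. Choose a section $a\mapsto b$ of $H'\to\mathfrak a'$ with $f(b)=0$. Then $(v,a)\mapsto v\,b\,F(b)$ is an isomorphism $V\times\mathfrak a'\to\mathcal Y$. For $u=bF(b)$ we have
$$u^{-1}F(u)=\bigl(F(b)^{-1}b^{-1}F(b)b\bigr)\cdot b^{-1}F^2(b).$$
So in these coordinates $\varphi=f(v)^q-f(v)+\omega(F(a),a)$. By Lang's theorem the last term is $\sum_{i=1}^d a_i^{q+1}$ in a suitable basis. Hence $[\mathcal Y,\varphi]=q^d\xi^d$ by 2.3(a).

As in 3.2(b), only those $\tau$ lying over $\psi_f$ contribute to 3.2(a). By (a) there is exactly one such $\tau$, the Heisenberg representation, of dimension $q^d$. Thus $[\mathcal Y,\varphi]_{\tau^*}=\xi^d$ and $R_f(t_y)=q^d[X_y]_\tau$. We obtain
$$R_f(t_y)=|W_J|\,q^d\xi^d\,\mathcal I_H(y).$$
Now (b) and 3.4(c) give $\mu_\rho\in\mathcal K_0$.

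**4.3.** It remains to treat $G_2$, $F_4$ and $E_8$, where $S=1$ and $\mathcal O$ is even. The dominant cocharacter $x$ is the same for all cuspidal $\rho$, and the corresponding forms $f$ lie in the open $L$-orbit $\Omega\subset\mathfrak g_2^*$. Let $\mathcal A=t_J\mathbf Q[W]t_J$. We claim:

(a) *The restriction of $R_f$ to $\mathcal A$ is independent of $f\in\Omega^F$, and it is multiplicative.*

The first assertion follows from 3.2(e), since $V\cap D_y$ is stable under conjugation by $L$.

For the second, apply 2.4 to
$$Y=\{(v,B,B')\in V\times\mathcal B\times\mathcal B:B\subset Q_{z_0},\ B'\subset Q_{vz_0}\},$$
and extend $\Theta(w)=[Y(w),f(v)]$ linearly. Then $\Theta(t_y)=|W_J|^2[V\cap D_y,f]$, so $\Theta=|W_J|R_f$ on $\mathcal A$. By 2.4(a),
$$\Theta(t_yt_{y'})=|W_J|^3\,[\{(v,z)\in V\times\mathcal P:(z_0,z)\in y,\ (z,vz_0)\in y'\},\ f(v)].$$
The action $v\mapsto\eta_z(t)v$ shows that only the orbit $Vz_0$ contributes. On it write $z=uz_0$ and $v=uu'$. The last bracket becomes $[V\cap D_y,f]\,[V\cap D_{y'},f]$. This proves (a).

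**4.4.** The special character $\chi$ has nonzero $W_J$-invariants. So $\mathcal A$ contains an idempotent $a$ which has rank one in $\chi$ and is zero in all other irreducible representations of $W$. By 4.3(a), the element
$$\varepsilon=R_f(a)=\sum_{\rho'}n_{\rho'}(f)\,\langle\rho',R_\chi\rangle\,\mu_{\rho'}$$
is an idempotent of the group algebra $\mathbf Q[\Pi]$, independent of $f\in\Omega^F$.

The numbers $\langle\rho',R_\chi\rangle$ are positive on the family and zero elsewhere [L2, 4.23]. So $\varepsilon$ has nonnegative coefficients, and its support contains $\mu_\rho$ for every cuspidal $\rho$. The support of such an idempotent is a finite subgroup $C$, and its coefficients add up to $1$. Looking at a largest coefficient of $\varepsilon^2=\varepsilon$ shows that all coefficients equal $1/|C|$. We claim:

(a) $C=\{1\}$.

An automorphism $\gamma$ of the coefficient field acts on motives, with $\gamma(\mu_\rho)=\mu_{\gamma\rho}$. It carries $\psi_f$ to $\psi_{cf}$ for some $c\in\mathbf F_p^*$. As $x/2$ is a cocharacter, $cf$ is $T^F$-conjugate to $f$. Hence $n_{\gamma\rho}(f)=n_\rho(f)$.

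Put $r=3$ for $G_2$ and $F_4$, and $r=5$ for $E_8$. We use two Galois orbits of cuspidal characters; see [Ca, 13.9] for the multiplicities and [Ge] for the character fields.

- The characters $\rho_j=G[\zeta_r^j]$, $0<j<r$, have field $\mathbf Q(\zeta_r)$, and $\langle\rho_j,R_\chi\rangle=1/r$.
- The members of the orbit $\{G_2[-1]\}$, $\{F_4[\pm i]\}$ or $\{E_8[\pm i]\}$ have values in $\mathbf Q(i)$. Their multiplicities in $R_\chi$ add up to $1/2$.

Compute $\varepsilon$ with an $f$ for which $n_{\rho_1}(f)>0$. Then $\varepsilon-\frac1r\sum_j\mu_{\rho_j}$ has nonnegative coefficients. If some $\mu_{\rho_j}=1$, then all of them are $1$. In that case $1/|C|\ge(r-1)/r>1/2$, and (a) holds.

Otherwise the coefficient of $1$ is at most $1/r$, while that of $\mu_{\rho_1}$ is at least $1/r$. So $|C|=r$, and the $\mu_{\rho_j}$ are the distinct elements of $C-\{1\}$. Choose $\gamma$ fixing $i$ and moving $\zeta_r$. It fixes no element of $C-\{1\}$. Hence $\mu_\rho=1$ for the characters $\rho$ of the second orbit. Computing $\varepsilon$ with an $f$ attached to that orbit shows that the coefficient of $1$ is at least $1/2$. This contradicts $|C|=r$ and proves (a).

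Thus $\mu_\rho=1$ for every cuspidal $\rho$ in these three types. This establishes 2.6(a), and with it Theorem 1.2. ∎

**4.5.** Let $G$ be arbitrary again. The groups $K_n(E)$, $n>0$, are torsion (Harder), so the finite sums of objects $\xi^{\otimes i}[j]$ form a thick subcategory. By Theorem 1.2 and induction over boundary strata, it contains the motive of every $X(w_1,\dots,w_r)$. Consequently:

(a) *The conclusion of Theorem 1.2 holds for every smooth projective variety which has a finite partition into locally closed subvarieties of the form $X(w)$.*

We also obtain a motivic counterpart of [L1, 2.3(a)].

(b) *Let $w$ have minimal length among the elements such that the irreducible representation $\rho$ occurs in $H^*_c(X(w))$. Then $(\rho\otimes\mathsf M(X(w)))^{G^F}$ is a direct sum of copies of $\xi^{\otimes\ell(w)}$.*

Let $X$ be the compactification given by a reduced word for $w$. By minimality and the partition in 2.4, the $\rho$-part of the motive of $X-X(w)$ has no cohomology. It lies in the subcategory above, so it is zero. Hence $X(w)$ and $X$ have the same $\rho$-part. Its cohomology vanishes in degrees below $\ell(w)$ by [OR], and then in degrees above $\ell(w)$ by the hard Lefschetz theorem. Theorem 1.2 now gives (b).

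## References

[ABS] H. Azad, M. Barry, G. Seitz, *On the structure of parabolic subgroups*, Comm. Algebra 18 (1990).

[Ba] E. Barinaga, *On the Picard group of Deligne–Lusztig varieties*, arXiv:2611.35753.

[Bo] M. Bondarko, *$\mathbf Z[1/p]$-motivic resolution of singularities*, Compos. Math. 147 (2011).

[Ca] R. Carter, *Finite groups of Lie type*, Wiley, 1985.

[CP] M. Clarke, A. Premet, *The Hesselink stratification of nullcones and base change*, Invent. Math. 191 (2013).

[DL] P. Deligne, G. Lusztig, *Representations of reductive groups over finite fields*, Ann. of Math. 103 (1976).

[DMR] F. Digne, J. Michel, R. Rouquier, *Cohomologie des variétés de Deligne–Lusztig*, Adv. Math. 209 (2007).

[Du] O. Dudas, *Deligne–Lusztig restriction of a Gelfand–Graev module*, Ann. Sci. ENS 42 (2009).

[DM] O. Dudas, G. Malle, *Modular irreducibility of cuspidal unipotent characters*, arXiv:1611.07373.

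[Ge] M. Geck, *Character values, Schur indices and character sheaves*, Represent. Theory 7 (2003).

[GM] M. Geck, G. Malle, *Cuspidal unipotent classes and cuspidal Brauer characters*, J. London Math. Soc. 53 (1996).

[Ha] S. H. Hansen, *Picard groups of Deligne–Lusztig varieties*, Beiträge Algebra Geom. 43 (2002).

[Ho] R. Howlett, *Normalizers of parabolic subgroups of reflection groups*, J. London Math. Soc. 21 (1980).

[Ja] U. Jannsen, *Motives, numerical equivalence, and semi-simplicity*, Invent. Math. 107 (1992).

[Ka] N. Kawanaka, *Generalized Gelfand–Graev representations and Ennola duality*, Adv. Stud. Pure Math. 6 (1985).

[Kel] S. Kelly, *Voevodsky motives and $l$dh-descent*, Astérisque 391 (2017).

[Kem] G. Kempf, *Instability in invariant theory*, Ann. of Math. 108 (1978).

[LZ] C. Li, W. Zhang, *On the arithmetic Siegel–Weil formula for GSpin Shimura varieties*, arXiv:2106.15038.

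[LO] I. Losev, V. Ostrik, *Classification of finite-dimensional irreducible modules over $W$-algebras*, Compos. Math. 150 (2014).

[L1] G. Lusztig, *On the cleanness of cuspidal character sheaves*, arXiv:1101.0752.

[L2] G. Lusztig, *Characters of reductive groups over a finite field*, Ann. of Math. Studies 107, 1984.

[L3] G. Lusztig, *Homology bases arising from reductive groups over a finite field*, in Algebraic groups and their representations, Kluwer, 1998.

[MP] A. Moy, G. Prasad, *Unrefined minimal $K$-types for $p$-adic groups*, Invent. Math. 116 (1994).

[Oh] J. Ohmori, *The Tate conjecture over finite fields for projective schemes related to Coxeter orbits*, Hokkaido Math. J. 38 (2009).

[Or] S. Orlik, *The cohomology of Deligne–Lusztig varieties for the general linear group*, arXiv:1302.0428.

[OR] S. Orlik, M. Rapoport, *Deligne–Lusztig varieties and period domains over finite fields*, J. Algebra 320 (2008).

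[Ri] R. Richardson, *Affine coset spaces of reductive algebraic groups*, Bull. London Math. Soc. 9 (1977).

[SK] T. Shioda, T. Katsura, *On Fermat varieties*, Tôhoku Math. J. 31 (1979).

[Sp] N. Spaltenstein, *Classes unipotentes et sous-groupes de Borel*, Lecture Notes in Math. 946, 1982.

[Ta] J. Tate, *Algebraic cycles and poles of zeta functions*, in Arithmetical algebraic geometry, Harper and Row, 1965.

[Vo] V. Voevodsky, *Triangulated categories of motives over a field*, in Ann. of Math. Studies 143, 2000.
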